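# The 1D Lattice Kardar-Parisi-Zhang Equation out of Equilibrium: Hopf-Lax Formula with Error $t^{1/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lattice KPZ equation with divergence free drift at an arbitrary fixed coupling. Its dynamics does not preserve order and no exact solution is known. For every initial configuration with bounded slopes we prove that the height follows the Hopf-Lax formula, before and after shocks form, with an error of order $t^{1/3}$ up to logarithms. For flat initial data the height variance is $t^{2/3}$ up to logarithms, so the exponent is optimal. The proof uses the relative entropy weighted by an exponential of the height.

## 1 Introduction

A growing interface in one dimension is expected to follow a deterministic Hamilton-Jacobi equation and to deviate from it by a random amount of order $t^{1/3}$. This should hold for any initial shape and for generic local growth rules. The prediction goes back to Kardar, Parisi, and Zhang [1] and their equation

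$$\partial_th=\tfrac12\lambda_0(\partial_xh)^2+\nu_0\partial_x^2h+\sqrt{D_0}\,\xi ,\tag{1.1}$$

with $\xi$ space-time white noise. For exactly solvable models even the scaling limit is known [2,3]. The exponent has also been obtained by coupling, for (1.1) in [4], for interacting diffusions in [5], and for a large class of lattice recursions in [6]. The last paper also reports recent preprints on first and last passage percolation. Finite range exclusion processes have been treated by comparison with the TASEP [7,8]. All these models preserve the order of height profiles.

The same property underlies the classical derivations of the hydrodynamic equation beyond shocks [9,10]. Without it, the relative entropy method [11] stops at the first shock, and the compensated compactness method [12] needs a viscosity that diverges with the scale.

In this paper we consider the discretization of (1.1) proposed in [13],

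$$dh_j=\Big[\tfrac16\lambda_0(u_j^2+u_ju_{j+1}+u_{j+1}^2)+\nu_0(u_{j+1}-u_j)\Big]dt+\sqrt{D_0}\,dB_j,\qquad u_j=h_j-h_{j-1}.\tag{1.2}$$

Independent Gaussian slopes are invariant under (1.2). The drift of $h_j$ is not monotone in $h_{j\pm1}$, so order is not preserved at any $\lambda_0\ne0$. Sasamoto and Spohn [14] bounded the variance of the stationary two-point function between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace transforms, and conjectured KPZ scaling. If the coupling is sent to zero with the lattice spacing, (1.2) converges to (1.1) [15,16]. Here the coupling is fixed and the initial data are far from equilibrium.

We summarize the results. In suitable units, on a ring of $N$ sites and for $t\le N$, every initial profile with slopes bounded by $\log N$ evolves as

$$h_j(t)=\sup_y\Big\{h_y(0)-\frac{(j-y)^2}{2t}\Big\}+O\big((1+t)^{1/3}\log^CN\big)\tag{1.3}$$

with high probability. For flat initial data and $\log^CN\le t\le N$,

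$$t^{2/3}\log^{-C}N\le\operatorname{Var}h_j(t)\le t^{2/3}\log^CN .\tag{1.4}$$

The starting point is a property of the entropy solutions of $\partial_th=\frac12u^2$, $u=\partial_xh$. For $G\ge0$,

$$\frac d{dt}\int G(h)\,\tfrac12u^2\,dx\le-\frac1{12}\int G'(h)\,u^4\,dx .\tag{1.5}$$

This is the mechanism by which De Lellis, Otto, and Westdickenberg [17] deduce uniqueness from a single entropy inequality. In Section 3 we replace $\frac12u^2$ by the conditional entropy of a slope given all heights to its left. Entropy balances for marginals are classical, see [18] for their use at shocks. The new point is that, with one correction term, $u^4$ becomes

$$m^4+3m^2k+3k^2,\tag{1.6}$$

where $m$ is the conditional mean and $1+k$ the conditional variance of the slope. This form is positive definite, and the computation stays accurate down to the KPZ scale.

Section 2 states the main theorem and turns rare events into small drifts, following Föllmer [19]. Section 4 shows that the slopes stay bounded, using a truncation argument modelled on Lewis [20]. The bound (1.3) is proved in Section 5 and (1.4) in Section 6.

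## 2 The lattice KPZ equation

Let $\lambda_0\ne0$ and $\nu_0,D_0>0$. After rescaling height and time and subtracting a constant velocity, (1.2) becomes

$$dh_j=\big[w(u_j,u_{j+1})+\nu(u_{j+1}-u_j)\big]dt+\sqrt{2\nu}\,dB_j,\qquad w(z,a)=\tfrac16(z^2+za+a^2-2),\tag{2.1}$$

with a single parameter $\nu>0$. We impose $u_{j+N}=u_j$ and $B_{j+N}=B_j$. With $q(z,a)=\frac16za(z+a)$ one has

$$a\big(w(a,b)-w(z,a)\big)=q(a,b)-q(z,a),\tag{2.2}$$

$$(z-a)w-(\partial_z-\partial_a)w=\tfrac16(z^3-3z)-\tfrac16(a^3-3a).\tag{2.3}$$

By (2.2) the nonlinearity conserves $\sum u_j^2$. Hence solutions are global, and for the data below each moment of $h_0(t)-h_0(0)$, $t\le N$, is bounded by a power of $N$. We interpolate $h$ linearly between sites and set

$$\mathcal H_th(x)=\sup_{y\in\mathbb R}\{h(y)-(x-y)^2/2t\},\qquad\ell=\log N .$$

The operators $\mathcal H_t$ form an order preserving semigroup of contractions in the supremum norm.

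**Theorem 2.1.** *For every $\nu>0$ there is $C$ with the following property. Let $N\ge C$ and $|u_j(0)|\le\ell$ for all $j$. With probability at least $1-e^{-\ell^2/2}$, for all $0\le s\le t\le N$,*

$$\max_j|u_j(t)|\le\ell^C,\qquad\|h(t)-\mathcal H_{t-s}h(s)\|_\infty\le\ell^C(1+t-s)^{1/3}.\tag{2.4}$$

Below, $c$ and $C$ depend only on $\nu$, and $N$ is large. A small number $\eta>0$ will be fixed in Section 4. Set

$$A=\ell^{30},\qquad L=\lceil A^{1/\eta}\rceil,\qquad M=A\sqrt L,\qquad V=A\ell^2 .$$

We call a path *regular* on a time interval if, on that interval,

$$\sum_{i<j\le i+L}u_j^2\le M^2\ \text{ for all }i,\qquad|B_j(t)-B_j(s)|\le\ell^2|t-s|^{1/3}\ \text{ for }|t-s|\le1 .\tag{2.5}$$

Then $|u_j|\le M$ and $|h_i-h_j|\le A(|i-j|+L)$. An event is *rare* if its probability is at most $N^Ce^{-\ell^2}$. Failure of the second condition in (2.5) is rare.

A regular path moves by at most $N^{-1/4}$ in time $1/N$. We may therefore restrict all times to a grid of mesh $1/N$ and use union bounds over sites and times. By the Markov property, each event to be estimated may be started at time $0$ from a deterministic configuration.

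**The conditioned process.** Fix a site $x$ and times with $L\le\tau\le N/M^3$ and $0\le t_1\le T-\tau\le\tau$. Set

$$\kappa=\frac1{T-t},\qquad\zeta_j=\tfrac12\kappa(j-x)^2,\qquad v_j=\kappa(j-x).$$

On regular paths $\max_j(h_j-\zeta_j)=\mathcal H_{T-t}h(t)(x)+O(M)$. Let $\mathcal B$ be an event on which the path is regular on $[0,t_1]$, and suppose $P(\mathcal B)\ge e^{-S}$ with $S\le N$. We make three modifications.

1. We solve (2.1) on the segment $|j-x|\le2M^2\tau$ with the same noise. The slopes in the drift are truncated at $\pm M$, and the end sites have zero drift. This drift has Lipschitz constant $CM$. By Picard iteration, on $\mathcal B$ the solution differs from the original one by at most $N^C(CM\tau)^d/d!$ at distance $d$ from the ends. For $|j-x|\le M^2\tau$ this is less than $N^{-10}$.

2. We pass to $P(\,\cdot\,|\mathcal B)$. Under this measure $dB_j=d\tilde B_j+\varphi_jdt$, with independent Brownian motions $\tilde B_j$ and an adapted drift satisfying $E\int\sum\varphi_j^2\,dt\le2S$ [19].

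3. We subtract $\zeta_j$ from $h_j$ and add $N^{-10}X_j$. The $X_j$ are independent, constant in time, and have density proportional to $\exp(-1/(1-X^2))$ on $(-1,1)$.

The result is called the conditioned process, and we denote it again by $h,u$. It satisfies

$$dh_j=[\omega_j+\nu(u_{j+1}-u_j)+f_j]\,dt+\sqrt{2\nu}\,d\tilde B_j .\tag{2.6}$$

In the *window* $|j-x|\le V\tau$ we have $|u_j|\le2M$ and

$$\omega_j=w(u_j,u_{j+1})+\tfrac12v_j(u_j+u_{j+1}).$$

Elsewhere $\omega_j$ is a function of $t,h_{j-1},h_j,h_{j+1}$. The term $f_j$ collects $\sqrt{2\nu}\varphi_j$, errors $O(MN^{-10})$, and in the window the term $\frac\kappa{12}(u_{j+1}-u_j)+O(\kappa)$ produced by $\zeta$. By (2.5),

$$\beta(t)=\sum_jEf_j^2\quad\text{satisfies}\quad\int_0^{t_1}\beta\,dt\le CS+A^4 .\tag{2.7}$$

Let $p$ be the density of the conditioned process at time $t$, and let $p_j$ be its marginal on the sites $\le j$. These are smooth and compactly supported, and

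$$p_{j+1}/p_j\le CN^{10}.\tag{2.8}$$

By Jensen's inequality every spatial derivative of $p_j$ is $O(p_j^{1-\delta})$ for each $\delta>0$. This justifies the differentiations and partial integrations below. Differentiating $\int p\log p$ and using (2.7) shows that $J(t)=E|\nabla\log p|^2$ satisfies $\int J\,dt\le N^C$.

## 3 Entropy weighted by the height

Let $E_j$ be the conditional expectation given the sites $\le j$, and set

$$D_i=\partial/\partial h_i,\qquad R_i=D_i\log p+u_i-u_{i+1}.$$

We drop the index $j$ and denote the shift $j\to j+1$ by a prime. Thus $D=D_j$ and $R'=R_{j+1}$. Further let $\Delta=E_{j+1}-E_j$ and

$$z=u_j,\quad a=u_{j+1},\quad b=u_{j+2},\quad m=E_ja,\quad n=E_ja^2-1,\quad k=n-m^2,\quad y=a-m,\quad r=E_jR .$$

The conditional log-density of $a$ relative to the standard Gaussian is

$$\sigma=\log(p_{j+1}/p_j)+\tfrac12a^2+\tfrac12\log2\pi .$$

Its derivatives are

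$$D_i\sigma=\Delta R_i\ \ (i<j),\qquad D\sigma=\Delta R-m,\qquad\theta:=D'\sigma=m'+r' .\tag{3.1}$$

Partial integration gives

$$E[(z-a)X]=E[(D+R)X],\qquad E_j[(a-b)X]=E_j[(D'+R')X],\tag{3.2}$$

$$E_j[aX]=E_j[(D'+\theta)X]\quad\text{if $X$ depends only on the sites }\le j+1 .\tag{3.3}$$

Without $f$, the generator of (2.6) is $\mathcal L=\mathcal A+\mathcal S$. Here $\mathcal A=\sum\omega_iD_i$, and $E\,\mathcal SX=-\nu\sum_iE[R_iD_iX]$.

**Weights and edge terms.** Let $G_j=e^{\gamma h_j}$, where $\gamma\tau\ge A^{-2}$ and $\gamma M\le1$. Let $G^*(t)$ be a deterministic bound on $\max_jG_j$. Sums over $j$ run over the window. For a positive weight $H_j$ depending on the sites $\le j$, define the dissipation

$$\mathcal D_H=\sum_jE\Big[H\Big(r'^2+\sum_{i\le j}(\Delta R_i)^2\Big)\Big].$$

By (2.5), $G_j\le e^{-\ell^3}G^*$ for $|j-x|\ge V\tau/2$. Shifting a summation index therefore produces edge terms of size at most $e^{-\ell^3}N^CG^*(1+J)$. We add $e^{-\ell^2}G^*(1+J)$ to $\mathcal D_H$ and $e^{-\ell^2}(1+J)$ to $\beta$. Then (2.7) remains valid and all edge terms are absorbed. We do not display them.

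By orthogonality of martingale increments,

$$\sum_jE[G\,(E_{j+d}R)^2]\le C\mathcal D_G\qquad\text{whenever }\gamma Md\le C .\tag{3.4}$$

**Lemma 3.1.** *Let $H_j\le CG^*$ be a smooth positive function of the sites $\le j$. Set $g=H-H'$ and $\hat\omega=\frac16(ab+b^2-1)+\frac12v'b$. Then*

$$\begin{aligned}\frac d{dt}\sum_jE[H\sigma]={}&-\nu\mathcal D_H+\sum_jE\Big[\sigma\mathcal LH+\hat\omega(g\theta+D'g)+\nu m'(D'g-gr')+\tfrac12\kappa H(a^2-1)\Big]\\&+\sum_jE\Big[\sigma\sum_if_iD_iH+gf'm'\Big]+O\big((G^*\beta\,\mathcal D_H)^{1/2}+G^*\beta\big).\end{aligned}\tag{3.5}$$

**Proof:** Since $E_j\partial_t\sigma=0$, we only have to apply the generator to $H\sigma$. Apart from $\sigma\mathcal LH$, the symmetric part contributes $\nu\sum_iE[(D_iH-HR_i)D_i\sigma]$. By (3.1), the sum of this over $j$ is $-\nu\mathcal D_H+\nu\sum_jE[m'(D'g-gr')]$.

For $i<j$ we have $E[H\omega_iD_i\sigma]=0$. The sites $j$ and $j+1$ give

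$$E\big[H\omega R-H\omega(m+r)+H\omega'\theta\big].$$

Let $\phi_v(z)=\frac16(z^3-3z)+\frac12v(z^2-1)$. By (2.3) and (3.2),

$$E[H\omega R]=E\big[H(\phi_v(z)-\phi_v(a))-\omega DH\big].$$

After a shift of index, the sum over $j$ is therefore that of

$$E\big[\omega'(g\theta+D'g)-g\phi_{v'}(a)+\tfrac12\kappa H(a^2-1)\big].$$

By (3.3), the part $\omega'-\hat\omega=\frac16(a^2-1)+\frac12v'a$ cancels the term $g\phi_{v'}(a)$.

Finally, $f$ contributes the displayed terms and $\sum_jE[H(f'r'+\sum_{i\le j}f_i\Delta R_i)]$. Here $f_i$ may be replaced by $\Delta f_i$, and $\sum_jE(\Delta f_i)^2\le Ef_i^2$. The Schwarz inequality completes the proof. $\square$

We now compute (3.5) to the accuracy of the KPZ scale. Let $0<\epsilon\le M^{-2}$ and assume

$$\tau^{-1}\le\gamma\le\min(\tau^{-1/3},\epsilon^4),\qquad\mu=\epsilon^{-1}(\gamma\tau)^{-1/2}.\tag{3.6}$$

Then $\gamma\le\epsilon\mu$ and $\kappa/\gamma\le\epsilon^2\mu^2$. Define

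$$Z=\sum_jEG,\qquad\langle X\rangle=Z^{-1}\sum_jE[GX],\qquad\|X\|^2=\langle X^2\rangle,\qquad\mathcal I=\mathcal D_G/Z,$$

$$\mathcal W=\sum_jE\big[G(\sigma+\tfrac12\gamma mk)\big],\qquad\mathcal N=\langle m^4+k^2\rangle+\mu^4+\mathcal I/\gamma .$$

**Proposition 3.2.** *With $C$ independent of $\epsilon$,*

$$Z^{-1}\dot{\mathcal W}\le-\frac\gamma{12}\langle m^4+3m^2k+3k^2\rangle-\frac\nu2\mathcal I+M^C\epsilon\gamma\mathcal N+CG^*\beta/Z,\tag{3.7}$$

$$\big|Z^{-1}\dot Z-\tfrac12\gamma\langle n\rangle\big|\le M^C\epsilon\gamma\mathcal N^{1/2}+\gamma(G^*\beta/Z)^{1/2}.\tag{3.8}$$

For the proof we use the following terminology.

- $X$ has *order two* if $\|X\|\le M^C\mathcal N^{1/2}$.
- $X$ is *small* if $\|X\|\le M^C\epsilon\mathcal N^{1/2}$.
- The sign $\approx$ means equality up to terms whose average is $O(M^C\epsilon\mathcal N)$.

Factors bounded by $M^C$ do not change these classes, and a small quantity times one of order two is $\approx0$. The quantities $m^2,k,n$ have order two. The quantities $\gamma m,\gamma^2,\kappa/\gamma$ are small. By (3.4), $R$ and $R'$ count as small when they multiply functions of the sites $\le j+2$.

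We shall use the shift identity $\langle e^{\gamma a}X'\rangle=\langle X\rangle$ and the notation

$$\xi=m'-m,\qquad\tilde\theta=\theta-m=\xi+r',\qquad\tilde\sigma=\sigma-my-\tfrac12m^2,\qquad k_3=E_jy^3,\qquad\bar a=(e^{\gamma a}-1)/\gamma .$$

Thus $e^{\tilde\sigma}$ is the conditional density of $y$ relative to the standard Gaussian measure.

**Lemma 3.3.** *The quantities*

$$n'-n,\quad m\xi,\quad\xi^2,\quad mk,\quad k^2,\quad\xi-ky,\quad\tilde\theta-ky,\quad k_3,\quad Dk,\quad E_j\tilde\sigma$$

*are small, and $\xi,\tilde\theta,\tilde\sigma,Dm$ have order two.*

**Proof:** From (3.2),

$$E_j\xi=-E_jR',\qquad E_j(n'-n)=-E_j[(a+b)R'],\qquad E_j[y\xi]=k-E_j[yR'].\tag{3.9}$$

Differentiating the conditional moments gives

$$Dm=k+E_j[yR],\qquad Dk=k_3+E_j[y^2\Delta R],\qquad D_im=E_j[y\Delta R_i],\qquad D_ik=E_j[y^2\Delta R_i]\tag{3.10}$$

for $i<j$. For $X$ depending on the sites $\le j$, the shift identity yields

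$$\|X'-X\|^2=-\gamma\langle\bar aX'^2\rangle-2\langle XE_j(X'-X)\rangle .\tag{3.11}$$

For $X=n$ the right side is at most $M^C\gamma^{1/2}\mathcal N$, so $n'-n$ is small. For $X=m^2$ we have $E_j(X'-X)=E_j\xi^2-2mE_jR'$. Therefore

$$\|m'^2-m^2\|^2+2\|m\xi\|^2\le M^C\gamma^{1/2}\mathcal N .$$

It follows that $m\xi$, $\xi^2$ and $k'-k$ are small. By the last identity in (3.9), so are $mk$ and $k^2$.

Let $\psi=\xi-ky$. By (3.9) and (3.10), $E_j\psi$ and $D'\psi$ are small. We apply the Gaussian Poincaré inequality $\operatorname{Var}F\le\int(\partial F)^2$ to $F=e^{\tilde\sigma/2}$ and to $F=\psi e^{\tilde\sigma/2}$. The first choice gives $\int(1-e^{\tilde\sigma/2})^2\le\frac12E_j\tilde\theta^2$. The second then gives

$$E_j\psi^2\le2(E_j\psi)^2+2E_j(D'\psi)^2+\tfrac12E_j[\psi^2\tilde\theta^2]+E_j\psi^2\,E_j\tilde\theta^2 .$$

The last two terms are bounded by $M^CE_j[\xi^4+k^4+r'^2]$. Hence $\psi$ and $\tilde\theta-ky$ are small, and so are $m\tilde\theta$ and $k\tilde\theta$. By (3.3), $k_3=E_j[y^2\tilde\theta]$, which equals $kk_3$ plus a small term. Since $kk_3=E_j[y^2k\tilde\theta]$ is small, so are $k_3$ and $Dk$.

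The Gaussian logarithmic Sobolev inequality [21] states that $0\le E_j\tilde\sigma\le\frac12E_j\tilde\theta^2$. By (2.8), $\tilde\sigma\le M^C$. Hence $E_j\tilde\sigma\le E_j\xi^2+M^C(E_jr'^2)^{1/2}$ is small. Finally, $s^2e^s\le C(1+s_+)(se^s-e^s+1)$ gives $E_j\tilde\sigma^2\le M^CE_j\tilde\theta^2$. $\square$

**Proof of Proposition 3.2:** Apply (3.5) with $H=G$, so that $g=-\gamma G\bar a$. The time derivative of $\frac12E[Gmk]$ is obtained by applying the generator to $GY$, where

$$Y=\tfrac12\big(ky+m(y^2-1)\big)$$

and $m,k$ are frozen in time. Indeed $Y$ is the linearization of $\frac12mk$ in the conditional law. We have

$$D'Y=\tfrac12k+my,\qquad D_iY=\tfrac12\big(yD_ik+(y^2-1-k-2my)D_im\big)\quad(i<j).$$

The quantity $(D+D')Y$ is given by the last expression with $i=j$. Hence $Y_1=(\gamma+D+D')Y$ has order two, $E_jY_1=\frac12\gamma mk$, and $E_j[yY_1]$ is small.

The term $\frac12\kappa\langle n\rangle$ from (3.5) is $O(\epsilon\gamma\mathcal N)$. Leaving aside this term, $-\nu\mathcal I$, and the terms containing $f$, we find that $\dot{\mathcal W}/\gamma Z$ equals $T_1+T_2+T_3$, where

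$$\begin{aligned}T_1&=\langle\omega\sigma\rangle+\nu\langle(a-z+\gamma)\sigma\rangle,\\T_2&=-\big\langle\hat\omega\bar a\theta+\tfrac16(zm+n)+\tfrac12vm\big\rangle+\nu\langle m'\bar ar'-m\rangle,\\T_3&=Z^{-1}\textstyle\sum_jE\,\mathcal L(GY).\end{aligned}$$

*(i) The viscous terms.* By (3.1) and (3.2), the coefficient of $\nu$ in $T_1$ is $\langle m-R\sigma\rangle\approx\langle m-myR\rangle$. In $T_2$ it is $\approx\langle myR'-m\rangle$. In $T_3$ the sites $i<j$ contribute $O(M^C\mathcal I)$, by (3.10) and $E_jD_iY=0$. The sites $j$ and $j+1$ contribute $\approx\langle my(R-R')\rangle$. The sum is $\approx0$.

*(ii) The rest of $T_3$.* The sites $i<j$ do not contribute, so it equals $\langle\omega Y_1+(\omega'-\omega)D'Y\rangle$. With $P=\frac16(z+a+b)+\frac12v$ we have

$$\omega'-\omega=(b-z)P+\tfrac12\kappa(a+b),\qquad DP=D'P=0 .$$

Using (3.2) for $b-z$, and once more to remove the derivative from $D'Y_1$, we obtain

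$$\approx\langle(\omega-(a-b)P)Y_1\rangle-\langle Pmy(R+R')\rangle .$$

Now $\omega-(a-b)P$ is $\omega$ with $a$ replaced by $b$. Its $E_{j+1}$-expectation is $E_j\omega+(\frac16z+\frac12v)ky$ plus a small term. By the properties of $Y_1$, the first average is $\approx0$. Thus this part of $T_3$ is

$$\approx-\langle Pma(R+R')\rangle .\tag{3.12}$$

*(iii) The rest of $T_1$.* Let $P_1=\frac16(z+2a)+\frac12v$. Then $\omega=\frac12(a^2-1)+va+(z-a)P_1-DP_1$. By (3.2), for any $X$,

$$\langle\omega X\rangle=\big\langle(\tfrac12(a^2-1)+va)X+P_1(\gamma+D+R)X\big\rangle .\tag{3.13}$$

From (3.3) we get $E_j[y\tilde\theta]=k$ and

$$E_j[y\tilde\sigma]=E_j[\tilde\theta\tilde\sigma],\qquad E_j[(y^2-1)\tilde\sigma]=k+E_j[y\tilde\theta\tilde\sigma].$$

Replace $\tilde\theta$ by $ky$ and insert these identities once more. This gives $E_j[y\tilde\sigma]\approx0$ and $E_j[(y^2-1)\tilde\sigma]\approx k+k^2$. Also $E_j\tilde\sigma\le\frac12E_j\tilde\theta^2$ is $\approx0$ after multiplication by $m$, $k$ or $\gamma$. Therefore

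$$E_j[a\sigma]\approx m+\tfrac12m^3+mk,\qquad E_j[(a^2-1)\sigma]\approx k+2m^2+\tfrac12m^4+\tfrac52m^2k+k^2+mk_3 .$$

By (3.1),

$$E_j[P_1D\sigma]=-m\big(\tfrac16z+\tfrac13m+\tfrac12v\big)+\tfrac13E_j[yR].$$

By (3.2), $\gamma\langle zm^2\rangle\approx0$, and hence $\gamma\langle P_1\sigma\rangle\approx\langle\frac13\gamma m+\frac14\gamma vm^2\rangle$. Inserting all this in (3.13),

$$\begin{aligned}\langle\omega\sigma\rangle\approx\Big\langle&\tfrac12k+\tfrac23m^2-\tfrac16zm+\tfrac13\gamma m+\tfrac13yR+\tfrac14m^4+\tfrac54m^2k+\tfrac12k^2+\tfrac12mk_3\\&+\tfrac12v\big(m+m^3+2mk+\tfrac12\gamma m^2\big)+P_1maR\Big\rangle .\end{aligned}\tag{3.14}$$

*(iv) The rest of $T_2$.* We may replace $v'$ by $v$. Then

$$E_{j+1}\hat\omega=\tfrac16(am+n)+\tfrac12vm+\big(\tfrac16a+\tfrac12v\big)\xi+\tfrac16(n'-n).$$

Expanding $\bar a=a+\frac12\gamma a^2+O(\gamma^2M^3)$ gives

$$E_j[\hat\omega\bar a\theta]\approx mE_j[a\hat\omega]+E_j[a\hat\omega\tilde\theta]+\tfrac14\gamma vm^2 .$$

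Put $P_2=\frac16(2a^2+ab-1)+\frac12va$. By (3.2),

$$E_j[a\hat\omega]=\tfrac16E_j[2a^3-5a]+\tfrac12vn-E_j[P_2R'],\qquad E_ja^3=m^3+3m(1+k)+k_3 .$$

By (3.3), $E_j[a\tilde\theta]=k$ and $E_j[a^2\tilde\theta]=k_3+2mk$, and $E_jy^4-3$ has order two. Hence

$$E_j[a\hat\omega\tilde\theta]\approx\tfrac16(mk_3+2m^2k+nk)+\tfrac12vmk+\tfrac12k^2 .$$

Altogether this part of $T_2$ is

$$\approx-\Big\langle\tfrac16k+\tfrac13m^2+\tfrac16zm+\tfrac13m^4+\tfrac32m^2k+\tfrac23k^2+\tfrac12mk_3+\tfrac12v\big(m+m^3+2mk+\tfrac12\gamma m^2\big)-mP_2R'\Big\rangle .\tag{3.15}$$

*(v) The sum.* Add (3.12), (3.14), (3.15). The terms with $v$ and with $k_3$ cancel. By (3.2) and (3.10), $\langle zm\rangle=\langle m^2+\gamma m+k+yR+mR\rangle$. We arrive at

$$T_1+T_2+T_3\approx-\big\langle\tfrac1{12}m^4+\tfrac14m^2k+\tfrac16k^2\big\rangle+\tfrac16\big\langle m\big[(a^2-ab-2)R+(a^2-za-1)R'\big]\big\rangle .$$

Apply the second identity in (3.2) to $maR$ and the first to $GmaR'$, and subtract. Since $D'R=DR'$,

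$$\big\langle m\big[(a^2-ab-1)R+(a^2-za-1)R'\big]\big\rangle=-\langle(\gamma m+Dm)aR'\rangle\approx0 .$$

The shift identity gives $\langle mR\rangle\approx\langle mR'\rangle$. Formula (3.11) with $X=m$ gives $2\langle mR'\rangle\approx\|\xi\|^2\approx\langle k^2\rangle$. Thus

$$T_1+T_2+T_3\approx-\tfrac1{12}\langle m^4+3m^2k+3k^2\rangle .$$

*(vi) The terms with $f$.* Apart from the error term in (3.5), their contribution to $\dot{\mathcal W}/Z$ is

$$\gamma\Big\langle f(\sigma-D'Y+Y_1)+f'(D'Y-\bar am')+\sum_{i<j}f_iD_iY\Big\rangle .$$

The term $my$ cancels in both brackets, so both have order two. The sum over $i<j$ is estimated as in Lemma 3.1, using (3.10). The total is at most $\gamma M^C(\mathcal NG^*\beta/Z)^{1/2}$. This proves (3.7).

For (3.8) we write $\dot Z/\gamma Z=\langle\omega-\nu R+f\rangle$ and use (3.13) with $X=1$. Up to small terms, $\langle\omega\rangle$ equals $\frac12\langle n\rangle+\langle v(m+\frac12\gamma)\rangle$. The last average differs by a small term from $\langle v\bar a\rangle$, which is $O(\kappa/\gamma)$ by the shift identity. $\square$

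## 4 Bounds on the slopes

Proposition 3.2 presupposes regular paths, so we must exclude that energy concentrates on a few sites. In this section $\tau=L$. We write $L^{s+}$ for $L^{s+C\eta}$ with a numerical constant $C$. A small number $\alpha\le1/200$ will be fixed first, and then $\eta$ is taken much smaller than $\alpha$.

Consider a regular path in the window, with $\zeta$ subtracted. Any $L$ consecutive sites carry $\sum u_j^2\le L^{1+}$. The average of $h$ over $d\le L$ sites changes by at most $L^{1+}(1+|t-s|)/d$ between times $s$ and $t$. Optimizing in $d$ gives

$$|h_i(t)-h_j(s)|\le L^{1/2+}|i-j|^{1/2}+L^{2/3+}(1+|t-s|)^{1/3}\quad\text{for }|i-j|,|t-s|\le L_1:=\lceil L^{0.98}\rceil .\tag{4.1}$$

The lattice analogue of the integrand in (1.5) is

$$Q_j=\tfrac12\big(w(z,a)+\tfrac13\big)a^2-z\,q(z,a).$$

It is homogeneous of degree four and equals $-z^4/12$ for $z=a$. Hence

$$Q_j\le-c(z^4+a^4)+C(z-a)^4 .\tag{4.2}$$

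The viscosity alone cannot absorb the last term when the slopes are of order $M$. The next lemma gains the missing power by integrating in time.

Let $\chi$ be a tent function of height $1$ and half-width $L_1$, and set

$$Q=\sum\chi_jQ_j,\qquad F=\sum\chi_j(z^4+a^4),\qquad U=\sum\chi_j(z-a)^4,$$

$$\Lambda_0=L^{1.9},\qquad\varpi(s)=\min(1,\Lambda_0/s)^\alpha,\qquad\Phi(s)=s\,\varpi(s).$$

**Lemma 4.1.** *If $\alpha$ is small enough, then on every regular path and for every time interval $I_0$,*

$$\int_{I_0}Q\,dt\le\int_{I_0}\big(-c\Phi(F)+C\Phi(U)\big)dt+2\Lambda_0 .$$

**Proof:** Let $I=[s,t]$ have length at most $1$, and put $\hat h=h-\sqrt{2\nu}(B-B(s))$. Replacing $h$ by $\hat h$ changes $Q$ and $F$ by $O(L^{3/2+})$. We have

$$\partial_t\hat h_j=w(\hat u_j,\hat u_{j+1})+\tfrac13+O\big(V(V+|u_j|+|u_{j+1}|)\big).$$

Let $\bar h$ be a $C^1$ path with slopes $\bar u$ and with $|\hat h-\bar h|\le L^{2/3+}$. Differentiate $\mathcal M=\frac12\sum\chi_j(\hat h_j-\bar h_j)\hat u_{j+1}^2$, use (2.2), and sum by parts. This gives

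$$\int_IQ=\mathcal M(t)-\mathcal M(s)+\int_I\sum_j\chi_j\Big(\tfrac12\hat u_{j+1}^2\,\partial_t\bar h_j-\bar u_j\,q(\hat u_j,\hat u_{j+1})\Big)+O(L^{5/3+}|I|).\tag{4.3}$$

We make two choices of $\bar h$, both allowed by (4.1).

First let $\bar h$ be constant in time and equal to the moving average of $h(s)$ over $L^{1/3}$ sites. Then $|\bar u|\le L^{1/3+}$, and (4.3) gives $\int_IQ\le L^{11/6+}\le\Lambda_0$.

Next let $\bar h$ interpolate linearly between $\hat h(s)$ and $\hat h(t)$, so that $\mathcal M(s)=\mathcal M(t)=0$. Suppose that $\Lambda\ge\Lambda_0$, that $F(s),F(t)\le\Lambda$, and that the average of $F^{1/2}$ over $I$ is at most $\Lambda^{1/2}$. Then $\sum\chi(\partial_t\bar h)^2$ and $\sum\chi\bar u^4$ are at most $C\Lambda$. Hölder's inequality gives

$$\int_IQ\le C\Lambda^{1/4}\int_I(\Lambda+F)^{3/4}.$$

Let $F^*\ge F$ be the square of the uncentered maximal function of $F^{1/2}$ on $I_0$. Consider the components of $\{F^*>\Lambda\}$. The second estimate applies to those of length at most $1$ that contain no endpoint of $I_0$. For the others we use the first estimate on unit intervals. Thus

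$$\int_{F^*>\Lambda}Q\le C\Lambda^{1/4}\int_{F^*>\Lambda}(F^*)^{3/4}+2\Lambda_0 .$$

Integrate this against the probability measure $-d\varpi(\Lambda)$ on $(\Lambda_0,\infty)$. The result is

$$\int_{I_0}Q\,\big(1-\varpi(F^*)\big)\le C\alpha\int_{I_0}\Phi(F^*)+2\Lambda_0 .$$

By (4.2) and $U\le8F^*$, we also have $Q\varpi(F^*)\le-cF\varpi(F^*)+C\Phi(U)$.

The function $\Phi(s^2)$ has logarithmic derivative between $7/4$ and $2$. The weak type Hardy-Littlewood inequality therefore gives $\int\Phi(F^*)\le C\int\Phi(F)$. Distinguishing $F\ge\delta F^*$ from $F<\delta F^*$, we get

$$\Phi(F)\le\delta^{-\alpha}F\varpi(F^*)+\delta^{1-\alpha}\Phi(F^*).$$

For small $\delta$ it follows that $\int\Phi(F)\le C\int F\varpi(F^*)$. All constants are uniform in $\alpha\le1/200$, so a small $\alpha$ completes the proof. $\square$

Now let

$$(A^2L)^{-1}\le\gamma\le L^{-1},\qquad\ell V+(\gamma L)^{-1}\le K^2\le L^{0+},\qquad|\lambda|\le L^{-1+}.\tag{4.4}$$

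For the rest of this section $G_j=e^{\gamma h_j+\lambda t}$, and $G^*$ is a constant bound on these weights. Put $d_j=|z-a|\,\mathbf 1_{|z-a|>\ell}$. Since $F\le L^{2+}$, Hölder's inequality and the subadditivity of $\Phi$ give

$$\Phi(F)\ge L^{-\alpha}F,\qquad\Phi(F)\ge K\sum\chi|u|^3-CK^4L_1,\qquad\Phi(U)\le\sum_{\chi_j>0}\big(\ell^4+L^{1-\alpha/20}d_j^2\big).$$

By (4.1), $G$ is constant up to a factor $1+O(L^{-0.006})$ on space-time boxes of side $L_1$. We sum Lemma 4.1 over a partition of unity and over time intervals of length between $L_1/2$ and $L_1$, using a single interval if $t<L_1$. For every fixed $C'$ this yields

$$\int_0^t\sum_jG\big(Q_j+C'K|u_j|^3+L^{-2\alpha}u_j^4\big)\le C\int_0^t\sum_jG\big(K^4+L^{1-\alpha/20}d_j^2\big)+L\sum_jG_j(0).\tag{4.5}$$

The same bound holds for the conditioned process, which differs from a regular path by $O(N^{-10})$.

**Proposition 4.2.** *Under (4.4), the conditioned process has a functional $\Xi$ such that*

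$$\tfrac14\sum_jE[G(u_j^2+K^2)]\le\Xi\le2\sum_jE[G(u_j^2+K^2)],$$

$$\Xi(t)\le C\,\Xi(0)+CG^*\int_0^t\beta+\int_0^t\big[(\lambda-\gamma K^2)\Xi+C_1\gamma K^4Z\big].\tag{4.6}$$

**Proof:** Let $n_0=\lceil L^{1/10}\rceil$, and let $H_j$ be the average of $G_i$ over $j-n_0<i\le j$. Then $H/G=1+o(1)$. Set

$$X=\tfrac12\sum_j(G-H)a^2,\qquad\Xi=\sum_jE[H\sigma]+EX+K^2Z,\qquad s=\sigma-\tfrac12a^2 .$$

By (2.8), $s\le C\ell$. Since $|a|\le2M$, the conditional probability of $s<-s_0$ is at most $CMe^{-s_0}$. So $|s|$ may be treated as $O(\ell)$, up to errors $O(1/N)$. This gives the two-sided bound on $\Xi$.

Apply the first identity in (3.2) to $G\delta\rho$, where $\delta=z-a$ and $\rho=\min(1,e^{(\delta^2-\ell^2)/16})$. It gives

$$E[G(\tfrac12\delta^2-3)\rho]\le2E[G(E_{j+1}R)^2].$$

Hence

$$\sum_jE[Gd_j^2]\le C\mathcal D_G+Ce^{-\ell^2/16}Z .\tag{4.7}$$

Call a term *admissible* if it is bounded by an arbitrarily small multiple of $\mathcal D_G$ plus

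$$CG^*\beta+C\gamma\sum_jE\,G\big(K|u_j|^3+K^4+L^{-3\alpha}u_j^4\big).$$

In particular $\gamma\sum EGK^2u^2$ is admissible, and so is $\gamma L^{1-\alpha/20}\sum EGd^2$ by (4.7). We claim that

$$\dot\Xi=\lambda\Xi-\nu\mathcal D_H+\gamma\sum_jE[GQ_j]+\text{admissible terms}.\tag{4.8}$$

Put $\bar q=q(z,a)+\frac12vza$. By (2.2), $a(\omega'-\omega)=\bar q'-\bar q+\frac12\kappa a^2$. Therefore

$$\mathcal AX=\sum_j\Big[\tfrac12a^2\mathcal A(G-H)-(G_j-G_{j-1})\bar q-g\bar q'+\tfrac12\kappa(G-H)a^2\Big].$$

In (3.5) write $\sigma=\frac12a^2+s$ and $\theta=a+(\theta-a)$, and note that $a\hat\omega=\bar q'-a/6$. The terms $\frac12a^2\mathcal AH$ and $g\bar q'$ then cancel. We go through the remaining terms, using Young's inequality for products of slopes at nearby sites.

- We have
$$\tfrac12a^2\mathcal AG-(G_j-G_{j-1})\bar q=\gamma G\Big[Q_j+O\big(a^2+V(z^2+a^2)|z-a|+\gamma MV(1+z^4+a^4)\big)\Big].$$
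The error is admissible because $|z-a|\le\ell+d_j$.

- Let $\bar U$ be the root mean square of the slopes within distance $n_0+1$ of $j$. Then $\bar U^2\le L^{0.9+}$ and $|g|\le C\gamma G\bar U$. Also
$$|\theta-a|\le\ell+|r'|+E_{j+1}d_{j+1}.$$
In $g\hat\omega(\theta-a)$ the part with $\ell$ is admissible. The rest is bounded in expectation by
$$C\gamma G\big[L^{-3\alpha}\hat\omega^2+L^{3\alpha+0.9+}(r'^2+d_{j+1}^2)\big],$$
which is admissible too.

- We have $|\mathcal LH|\le C\gamma G(1+\bar U^2+V\bar U)$, $|\mathcal SH|\le C\gamma G(1+\bar U)$ and $|D'g|\le C\gamma G$. These bounds show that $s\mathcal LH$, $a^2\mathcal SH$, $ga$, $\hat\omega D'g$, $m'D'g$ and $m'gr'$ are admissible. The terms with $\kappa$ are admissible since $\kappa\le\gamma K^2$.

- The derivative $D_iX$ depends only on the sites within distance $n_0+1$ of $i$, and $\sum_i(D_iX)^2/G_i\le C\gamma^2n_0^3\sum Gu^4$. By (3.4) and the Schwarz inequality, $E\mathcal SX$ is admissible. The terms with $f$ are estimated in the same way.

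- In $K^2\dot Z$ we sum the transport term by parts, using $\gamma G(z+a)=G_{j+1}-G_{j-1}+O(\gamma^2G(z^2+a^2))$. Apart from $\lambda K^2Z$, what remains is admissible.

This proves (4.8). Integrate it in time and apply (4.5) with $C'$ large. The surplus of $K|u|^3$ provides the term $-\gamma K^2\Xi$, and (4.6) follows. $\square$

**Proposition 4.3.** *Outside a rare event, the path is regular on $[0,N]$.*

**Proof:** Steps 1 to 3 concern the time interval on which the path is regular.

*Step 1: lower bound.* For $0\le t-s\le L$,

$$h(t)\ge\mathcal H_{t-s}h(s)-\ell^3L .\tag{4.9}$$

To see this, follow the straight line from a maximizer in $\mathcal H_{t-s}h(s)(x)$ to $x$. Its velocity $v$ satisfies $|v|(t-s)\le CAL$. Average $h$ over an interval of length $d=L^{3/4}$ moving along this line. Since

$$w(z,a)\ge-\tfrac12v(z+a)-\tfrac12v^2-\tfrac13,$$

the drift of the average is at least $-\frac12v^2-\frac13-CM(1+|v|)/d$. The noise contributes $O(\ell^2L)$, by partial integration on unit time intervals. The average differs from the value on the line by at most $M\sqrt d\le L$. This proves (4.9).

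*Step 2: upper bound.* Take $\gamma=1/L$, $K^2=2\ell V$ and $\lambda=-4C_1\gamma K^2$, so that the last integrand in (4.6) is nonpositive. Normalize $\max G(0)=1$. Let $\mathcal B$ be the event that $t_1$ is the first grid time with $\max G\ge L^3$.

Suppose $P(\mathcal B)\ge e^{-\ell^2}$. With $G^*=2L^3$, (4.6) gives $\Xi(t_1)\le L^{3+}$. But $G$ is nearly constant over $L_1$ sites, so $\Xi(t_1)\ge cL_1L^3$. This is a contradiction.

Combining this with (4.9) and iterating, we see that outside a rare event $h^\sharp(t)=\mathcal H_Lh(t)$ satisfies

$$\|h^\sharp(t)-\mathcal H_{t-s}h^\sharp(s)\|_\infty\le\Gamma(t-s+L)\quad\text{for all }s\le t,\qquad\Gamma=CA\ell^3 .\tag{4.10}$$

*Step 3: slopes on the scale $L$.* If a function is within $\delta$ of an $A_0$-Lipschitz function, then its image under $\mathcal H_s$ is $(A_0+2\sqrt{\delta/s})$-Lipschitz. This follows by comparing a maximizer with the point $2\sqrt{\delta s}$ closer to $x$.

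Apply this along the times $t(1-2^{-i})$, until the remaining time is of order $L$. By (4.10), each of the $O(\ell)$ steps increases the Lipschitz constant by $O(\sqrt\Gamma)$. So $h^\sharp(t)$ is within $C\Gamma L$ of an $A'$-Lipschitz function, where $A'=\ell^3\sqrt A$.

Now $h\le h^\sharp$, and (4.9) gives $h(t)\ge h^\sharp((t-L)_+)-2\ell^3L$. Together with (4.10) this yields

$$|h_j(s)-h_x(t)|\le C\big(A'|j-x|+A'^2L\big)\quad\text{for }|t-s|\le L .\tag{4.11}$$

*Step 4: the energy.* Suppose the first condition in (2.5) fails. Then at some grid time the path is still regular, and the $L$ sites next to some $x$ carry energy at least $M^2/2$. Start the clock a time $L$ earlier, or at the initial time if less than $L$ has elapsed. Let $\mathcal B$ be this event intersected with (4.11), and suppose $P(\mathcal B)\ge e^{-\ell^2}$.

Take $T=2L$, $\gamma=1/(A'^2L)$, $K=\ell A'$ and $\lambda=\gamma K^2=\ell^2/L$, and normalize $h_x(0)=0$. By (4.11),

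$$G\le Ce^{\lambda t},\qquad Z\le CA'Le^{\lambda t},\qquad G_j\ge ce^{\lambda t}\ \text{ for }|j-x|\le L .$$

Hence (4.6) gives

$$cM^2\le e^{-\lambda t_1}\Xi(0)+CA^4+CK^2A'L .$$

If $t_1=L$, the first term is $o(1)$. Otherwise we started at the initial time, where $|u_j|\le\ell$, and $\Xi(0)\le CK^2A'L$. In both cases $A^2L\le C\ell^{11}A^{3/2}L$, which is false for $A=\ell^{30}$. $\square$

## 5 The height for large $t$

We return to $G_j=e^{\gamma h_j}$ and the assumption (3.6). Fix $\epsilon=M^{-C_0}$, with $C_0$ so large that $M^C\epsilon\le M^{-5}$ for all constants $C$ in Section 3 and in the next two estimates. Set

$$\Theta=\mathcal W/Z+\mu^2 .$$

Since $E_j\sigma=\frac12m^2+E_j\tilde\sigma$, Lemma 3.3 gives

$$\Theta\ge\tfrac14\big(\|m\|^2+\langle\sigma\rangle+\mu^2\big),\qquad\big|\Theta-\mu^2-\tfrac12\langle m^2\rangle\big|\le M^C\epsilon\mathcal N^{1/2}.\tag{5.1}$$

We also need a lower bound on $Z$. Suppose that $\max_jG_j\ge e^{-5}G^*$ almost surely at a given time. Decompose $G'-G=\gamma G\bar a$ into its $E_j$-expectation and a martingale increment. Doob's inequality gives

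$$e^{-6}G^*\le\gamma Z(\|m\|+\gamma M^C)+\gamma M^C(G^*Z)^{1/2}.$$

Consequently

$$G^*\le C\gamma\,\Theta^{1/2}Z\le C\epsilon\,\Theta Z .\tag{5.2}$$

The form (1.6) is positive definite. So (3.7) and (3.8) imply

$$\frac d{dt}(\Theta Z)\le C_2\gamma\mu^2\,\Theta Z+CG^*\beta .\tag{5.3}$$

For $\Theta$ itself, the derivative of $1/Z$ adds $-\frac14\gamma\langle m^2\rangle\langle n\rangle$ to the main term. In the variables $m^2$ and $n$, the form (1.6) equals $m^4-3m^2n+3n^2$. Splitting $m^2$ and $n$ into their averages and their centered parts, we find

$$\langle m^4-3m^2n+3n^2\rangle+3\langle m^2\rangle\langle n\rangle\ge c\langle m^4+n^2\rangle .$$

Hence

$$\dot\Theta\le-c\gamma\mathcal N+C\gamma\mu^4+CG^*\beta/Z .$$

At times when (5.2) applies, we divide by $\Theta\le C\mathcal N^{1/2}$ and obtain, together with (3.8),

$$\frac d{dt}\log\Theta\le-c\gamma\mathcal N^{1/2}+C\gamma\mu^2+C\epsilon\beta,\qquad\Big|\frac d{dt}\log Z\Big|\le C\gamma\mathcal N^{1/2}+C\epsilon\beta .\tag{5.4}$$

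Note that $\gamma\mu^2\tau=\epsilon^{-2}$ and $|\log\Theta|\le C\ell$.

**Proof of Theorem 2.1:** By Proposition 4.3 we may restrict to regular paths, which gives the first bound in (2.4). Let $\epsilon^{-12}\le\tau\le N/M^3$. For the original process set

$$\Psi(t)=\max_j\big(h_j(t)-\zeta_j(t)\big),\qquad0\le t\le T-\tau .$$

We show that, outside a rare event,

$$-2\epsilon^{-6}\tau^{1/3}\le\Psi(t)-\Psi(0)\le\epsilon^{-3}\tau^{1/3}.\tag{5.5}$$

Normalize $\Psi(0)=0$.

*Upper bound.* Take $\gamma=\tau^{-1/3}$ and $G^*(t)=2\exp(C_2\gamma\mu^2t+\epsilon^{-2})$. Let $\mathcal B$ be the event that $t_1$ is the first grid time with $e^{\gamma\Psi}\ge G^*/2$. Suppose $P(\mathcal B)\ge e^{-\ell^2}$. Integrating (5.3) and using (2.7) gives $\Theta Z\le CA^4G^*$ at time $t_1$. This contradicts (5.2). Hence $\gamma\Psi\le(C_2+2)\epsilon^{-2}$ outside a rare event.

*Lower bound.* Take $\gamma=\epsilon^3\tau^{-1/3}$ and $n_0=\lceil\epsilon^{-3}\rceil$. By the upper bound, applied from every grid time, we may assume that $\gamma\Psi$ never increases by more than $1$.

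Suppose that, with probability at least $e^{-\ell^2}$, this holds and $\gamma\Psi$ reaches $-n_0$. Record for each $i\le n_0$ the first grid time at which $\gamma\Psi\le-i$. There are at most $N^{2n_0}$ such sequences. One of them defines an event $\mathcal B$ with $S=\ell^2+2n_0\ell$, and we let $t_1$ be its last time.

On $\mathcal B$, the quantity $\gamma\Psi$ stays within distance $2$ of a deterministic step function. So there is a deterministic $G^*(t)$ with $e^{-5}G^*\le\max G\le G^*$ at all times, and (5.4) holds throughout. The first inequality in (5.4) bounds $\int\gamma\mathcal N^{1/2}dt$. The second then gives

$$|\log Z(t_1)-\log Z(0)|\le C\big(\ell+\epsilon^{-2}+\epsilon S+\epsilon A^4\big)=o(n_0).$$

But the left side is at least $n_0-2\ell$, because $\max G\le\sum G\le N\max G$. This contradiction proves (5.5).

*Conclusion.* Let $t-s\le N/M^3$ and $\tau_i=2^{-i}(t-s)$. By (5.5),

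$$\|\mathcal H_{\tau_i}h(t-\tau_i)-\mathcal H_{\tau_{i+1}}h(t-\tau_{i+1})\|_\infty\le C\epsilon^{-6}\tau_i^{1/3}$$

as long as $\tau_i\ge2\epsilon^{-12}$. At the first index where this fails, regularity gives

$$\|\mathcal H_{\tau_i}h(t-\tau_i)-h(t)\|_\infty\le CM^2\epsilon^{-12}.$$

Summing over $i$ proves (2.4) for these $s,t$, since $M$ and $1/\epsilon$ are bounded by powers of $\ell$. A longer interval is split into $O(M^3)$ pieces, and the errors add because $\mathcal H$ is a contraction. $\square$

## 6 Flat initial data and continuum limit

For flat initial data the Hopf-Lax solution vanishes, and the error in (2.4) is the whole fluctuation.

**Theorem 6.1.** *Let $h(0)=0$. There is $C$, depending only on $\nu$, such that for $N\ge C$ and $\ell^C\le t\le N$,*

$$\ell^{-C}t^{2/3}\le\operatorname{Var}h_0(t)\le E\,h_0(t)^2\le\ell^Ct^{2/3}.$$

*Moreover, as $N\to\infty$, the law of $d^{-1/2}(h_d(t)-h_0(t))$ converges to the standard Gaussian, uniformly in these $t$ and in $1\le d\le\ell^{-C}t^{2/3}$.*

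**Proof:** The upper bound follows from Theorem 2.1 and the moment bounds noted after (2.3).

For the remaining statements take $\tau=\min(t,N/M^3)$ and $\gamma=\ell^{-C'}t^{-1/3}$. Choose $C'$ so large that $\gamma|h|\le1$ up to time $t$, outside a rare event. Then (3.6) holds if $C$ is large.

Start the clock at time $t-\tau$, with $x=0$ and $T=2\tau$. Let $\mathcal B$ be the event that the path is regular and $\gamma|h|\le1$. For all starting configurations outside a set of probability $o(1)$, we have $P(\mathcal B)=1-o(1)$. On $\mathcal B$ the weight $G_j$ is comparable to $e^{-\gamma\zeta_j}$, so (5.4) applies with constant $G^*$.

Since $\Theta\le C\mathcal N^{1/2}$ and $\epsilon\int\beta\le1$, the first inequality in (5.4) gives

$$\Theta\le C\mu^2+C(\gamma\tau)^{-1}\le C\mu^2$$

at the final time. Put $d_0=(\tau/\gamma)^{1/2}$. Then $Z\le Cd_0$, and $G_j\ge c$ for $|j|\le2d_0$. By (5.1) and $E_j\sigma\ge0$,

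$$\sum_{|j|\le2d_0}E\sigma_j\le C\mu^2d_0 .$$

By the chain rule and convexity, the relative entropy of a block of slopes with respect to independent standard Gaussians is at most the corresponding sum of the $E\sigma_j$. For blocks of length $d=o(\mu^{-2})$ starting in $[-d_0,d_0]$, it is therefore $o(1)$ on average over the position. By Pinsker's inequality the same holds for the total variation distance.

Undoing the modifications of Section 2 changes the sum of the slopes in such a block by $O(\mu d)+O(N^{-10})=o(\sqrt d)$. Now average over the starting configuration and use translation invariance. This proves the Gaussian limit, because $\mu^{-2}\ge\ell^{-C''}t^{2/3}$ for some $C''$.

Finally, for these $d$ we have $4\operatorname{Var}h_0(t)\ge E(h_d(t)-h_0(t))^2\ge d/2$. This gives the lower bound. $\square$

Thus the surface grown from a flat substrate has the equilibrium roughness up to the length $t^{2/3}$ and saturates beyond it, both up to logarithms.

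Theorem 2.1 has consequences for the two continuum limits contrasted in [14]. In the Euler scaling, suppose the initial slopes are bounded and $N^{-1}h_{Nx}(0)$ converges uniformly to a profile $\bar h(x)$. Then $N^{-1}h_{Nx}(Nt)$ converges to $\mathcal H_t\bar h(x)$ for $t\le1$, with a dynamical error $O(N^{-2/3}\log^CN)$. The slope field therefore converges weakly to the entropy solution of the inviscid Burgers equation, for shocks of any strength and at fixed viscosity.

In the KPZ scaling, Theorems 2.1 and 6.1 show that $\delta^{1/2}h_{x/\delta}(\delta^{-3/2}t)$, on a ring of $\delta^{-2}$ sites, has the correct normalization up to powers of $\log\delta^{-1}$.

We have not removed the logarithms, and the lower bound on the fluctuations is proved only for flat data. Nor do we identify the limit, which is expected to be the KPZ fixed point [2].
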